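\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\def\eps{\varepsilon}
\def\p{\partial}
\def\lU{\lesssim_U}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}
\title{Nonlinear inviscid damping of mixing layers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the asymptotic stability of a class of mixing layers $U(y)$ for the
two-dimensional Euler equations in $\TT\times\RR$. After a small, localized, analytic
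perturbation, the velocity converges to a nearby mixing layer at the Orr rates, and the
vorticity scatters. We assume that $U''/U'$ is analytic, bounded, and small at infinity, and
that the linearized flow tends weakly to zero. The result applies to $\tanh(y/L)$ for large
$L$, and to profiles with algebraic tails, such as $\arctan(y/L)$, for every $L$ above the
Kelvin--Helmholtz threshold. The proof propagates a radius of analyticity which depends on the
height and shrinks like $t^{-1}\log t$.
\end{abstract}
\maketitle

\section{Introduction}

We consider the incompressible Euler equations
\begin{equation}\label{Euler}
\p_tu+(u\cdot\nabla)u+\nabla p=0,\qquad \nabla\cdot u=0,\qquad u|_{t=0}=(U(y),0)+u_{\rm in},
\end{equation}
for $(x,y)\in\TT\times\RR$, with $\TT=\RR/2\pi\ZZ$. The profile $U$ is a mixing layer: it is
bounded and $U'>0$, so that it joins two uniform streams. The linearized equation for the
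$k$-th Fourier mode of the vorticity $\omega=\p_xu^2-\p_yu^1$ is
\begin{equation}\label{lin}
\p_t\omega_k+ikU\omega_k+ikU''G_k\omega_k=0,\qquad G_k=(k^2-\p_y^2)^{-1}.
\end{equation}
Grenier, Nguyen, Rousset and Soffer \cite{GNRS} proved inviscid damping for \eqref{lin} under
an almost sharp spectral condition, for data localized away from the edges of the spectrum.
Our aim is to prove inviscid damping for the nonlinear system \eqref{Euler}, with no spectral
localization.

\medskip

Nonlinear inviscid damping was first established by Bedrossian and Masmoudi \cite{BM}, for
Gevrey perturbations of the Couette flow. On the role of regularity, see \cite{LZ,DM}. Ionescu
and Jia treated the Couette flow in a channel \cite{IJ1} and the point vortex \cite{IJ3}, for
compactly supported perturbations. Ionescu and Jia \cite{IJ2} and Masmoudi and Zhao \cite{MZ}
then reached stable monotone flows in a channel, when $U''$ and the perturbation vanish near
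the walls; the corresponding linear theory goes back to \cite{WZZ}. Very recently, He, Iyer and
Zhao \cite{HIZ} allowed perturbations of the Couette flow which vanish to infinite order at the
walls. Guo and Luo \cite{GL} obtained damping in non-periodic channels by a different
mechanism, the evacuation of vorticity.

In all these nonlinear results on phase mixing, the shear rate is bounded below on the support
of the vorticity perturbation. For a mixing layer $U'$ is integrable, and the last term of
\eqref{lin} creates vorticity at arbitrarily large heights. At every time, part of the fluid
has therefore not begun to mix. To our knowledge, the damping results available for such
periodic flows are linear \cite{GNRS,CZZ}.

\medskip

We make three assumptions. For some $r_0,M,\delta>0$,
\begin{equation}\tag{\bf A1}
\begin{gathered}
U\text{ is bounded},\quad U'>0,\\
U''/U'\text{ is holomorphic and bounded by $M$ on }\{|\operatorname{Im}y|<r_0\},
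\end{gathered}
\end{equation}
\begin{equation}\tag{\bf A2}
\limsup_{|\operatorname{Re}y|\to\infty,\ |\operatorname{Im}y|<r_0}|U''(y)/U'(y)|\le\delta .
\end{equation}
The third assumption is a qualitative form of linear stability, with no rate:
\begin{equation}\tag{\bf A3}
\begin{gathered}
\text{for }k\neq0\text{ and data in }C_c^\infty(\RR),\text{ the solution of \eqref{lin}}\\
\text{tends weakly to $0$ in $L^2$ as }t\to+\infty .
\end{gathered}
\end{equation}
We shall see that {\bf(A3)} follows from the hypotheses of \cite{GNRS}. The main examples are
\begin{equation}\label{ex}
U(y)=\tanh(y/L),\qquad U(y)=\int_0^{y/L}\frac{ds}{(1+s^2)^\gamma}\quad(\gamma>1/2).
\end{equation}

\medskip

The following heuristic motivates our norms; it is not used in the proofs. Take
$U=\tanh(y/L)$. The fluid at the height where $tU'(y)\approx1$ is still unmixed. Its $k$-th
mode acts on the core of the layer with the factor $e^{-|k||y|}\approx t^{-|k|L/2}$. In the
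frame moving with the core, this signal has frequency about $kt$. One should thus not expect
the uniform Gevrey bounds that are propagated in \cite{BM,IJ2,MZ}. We use instead a radius of
analyticity $\sigma t^{-1}\log t$. It gives the frequency $kt$ the weight $t^{\sigma|k|}$,
which is compatible with the tails, and its decrease pays for the power of $t$ lost at each
echo. A high norm is allowed to grow like a fixed power of $t$, and low norms are recovered by
interpolation.

Several ingredients come from earlier work. The moving coordinates, and the idea of weights
which single out the Orr resonances, are due to \cite{BM}. Our majorant norms are related to
the generator functions of \cite{GNR}. Localization to regions of comparable shear appears in
\cite{CZZ}. Making a compact error small by a qualitative spectral property is in the spirit of
the conjugate operator method of \cite{GNRS}.

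\medskip

Section \ref{secmain} states the result and reformulates the equation. Section \ref{secnorm}
describes the norms and the two main estimates, which are proved in Sections \ref{secnl} and
\ref{secnonloc}. Section \ref{secproof} concludes the proof, and Section \ref{sectech} contains
the technical lemmas. We write $\br\xi=1+|\xi|$, $\overline F$ for the horizontal average, and
$P_{\neq}F=F-\overline F$.

\section{Nonlinear inviscid damping}\label{secmain}

\subsection{Main result}

\begin{theo}\label{main}
Let $r_0,M>0$ and let $n_0\ge1$ be an integer. There exist $\delta>0$ and $N_1$ such that, for
every $U$ satisfying {\bf(A1)--(A3)}, there are $\eps_0,C>0$ with the following property.
Let $u_{\rm in}$ be real and divergence free, and holomorphic on
$\{|\operatorname{Im}x|,|\operatorname{Im}y|<r_0\}$, with
\begin{equation}\label{data}
|u_{\rm in}(x,y)|\le\eps\,U'(\operatorname{Re}y)^{N_1},\qquad\eps\le\eps_0,
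\end{equation}
on that set. Then there are a mixing layer $U_\infty$, with
$|U_\infty-U|+|U_\infty'-U'|\le C\eps U'$, and a function $\omega_\infty$, such that the
smooth solution of \eqref{Euler} satisfies, for all $t\ge0$ and all $(x,y)$,
\begin{equation}\label{damp}
|u^1-\overline{u^1}|\le\frac{C\eps}{1+t}\,U'(y),\qquad
|u^2|+|\overline{u^1}-U_\infty|\le\frac{C\eps}{(1+t)^2}\,U'(y),
\end{equation}
\begin{equation}\label{scat}
\|\omega(t,x+tU_\infty(y),y)-\omega_\infty(x,y)\|_{C^{n_0}(\TT\times\RR)}\le\frac{C\eps}{1+t}.
\end{equation}
Assumption {\bf(A3)} may be omitted if $|U''/U'|\le\delta$ on the whole strip.
\end{theo}

Since $U'\in L^1\cap L^\infty$, \eqref{damp} gives the rates of the linearized Couette flow in
every $L^p$. Note that no smallness is required of $U''$ in the core of the layer.

\begin{cor}\label{cor}
Fix $r_0>0$ and $n_0\geq1$. The conclusion of Theorem \ref{main} holds in the following cases.
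\begin{enumerate}
\item[(i)] $U=V(y/L)$, where $V$ is $\tanh$ or any other profile satisfying {\bf(A1)} on some
strip, and $L\ge L_0(V,r_0,n_0)$.
\item[(ii)] $U=V(y/L)$ is the second profile in \eqref{ex} and $L>L_c$, where $-L_c^2$ is the
lowest eigenvalue of $-\p_y^2+V''/V$.
\end{enumerate}
\end{cor}

The threshold in (ii) is sharp, since \eqref{lin} has a growing mode when $L<L_c$
(\cite[Theorem 1.5]{Lin}; see \cite[Section 1]{GNRS}). For the hyperbolic tangent the linear
threshold is $L=1$, and the range $1<L<L_0$ is not covered here.

\begin{proof}[Proof of Corollary \ref{cor}]
In case (i), $|U''/U'|\le C/L$ on the strip, and the last sentence of the theorem applies with
$M=1$.

In case (ii), $U''/U'=-2\gamma y/(L^2+y^2)$. After reducing $r_0$, {\bf(A1)} holds, and
{\bf(A2)} holds for every $\delta$. The function $m_0=(-U''/U)^{1/2}$ is smooth and positive,
satisfies $|m_0^{(i)}|\le C_im_0$, and is $O(\br y^{-\gamma-1/2})$. Moreover
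$U''/(U-U(\pm\infty))=O(\br y^{-2})$, and $-\p_y^2-m_0^2\ge-L_c^2/L^2>-1$. These are the
hypotheses (H1)--(H3) of \cite{GNRS}. Under them, the following facts are proved in
\cite[Section 2]{GNRS}, for $k\ge1$:
\begin{itemize}
\item $\omega_k(t)=m_0S^{-1}e^{-iktH}Sm_0^{-1}\omega_k(0)$, with $S$ bounded and invertible
on $L^2$;
\item $H$ is self-adjoint, has spectrum $[U(-\infty),U(+\infty)]$, and has no eigenvalue;
\item $e^{-itH}g(H)\psi\to0$ in $H^{-1}$ if $\psi\in H^1$ and $g$ is smooth and compactly
supported in the interior of the spectrum.
\end{itemize}
Such vectors $g(H)\psi$ are dense, so $e^{-itH}\to0$ weakly. Negative $k$ follow by
conjugation, and {\bf(A3)} holds.
\end{proof}

\subsection{Conservative form of the equation}
We assume $r_0\le1$, rescale time so that $b:=U'\le1$ on $\RR$, and take $t=1$ as the initial
time. Following \cite{BM}, define new coordinates $(z,Y)$ by
\begin{equation}\label{coord}
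tU(Y)=U(y)+\int_1^t\overline{u^1}(s,y)\,ds,\qquad z=x-tU(Y).
\end{equation}
From now on $U$ and $b$ are evaluated at $Y$. Set
\[
y=Y+q(t,Y),\qquad J=1+\p_Yq,\qquad J_\pm=J^{\pm1}-1,\qquad D=\p_Y-tb\,\p_z ,
\]
so that $\p_x=\p_z$ and $\p_y=J^{-1}D$. We write the velocity and the vorticity as
\begin{equation}\label{vel}
u^1=U+bg-J^{-1}D\phi,\qquad u^2=\p_z\phi,\qquad
-\omega=\frac{b+\p_Y(bg)+f}{J}=:b+W,
\end{equation}
where $g=g(t,Y)$ and $\overline\phi=\overline f=0$. By \eqref{coord}, $\p_tY=g/t$ at fixed $y$.
The material derivative is then $\p_t+\frac gt\p_Y+J^{-1}\{\phi,\cdot\}$, where
$\{\phi,F\}=\p_z\phi\,\p_YF-\p_Y\phi\,\p_zF$. Since $\p_tJ+\p_Y(gJ/t)=0$, the vorticity
equation reads
\[
\p_t(J\omega)+\p_Y(gJ\omega/t)+\{\phi,\omega\}=0 .
\]
We separate its average, which we integrate once in $Y$. With $\Delta_t=\p_z^2+D^2$, this gives
\begin{equation}\label{sys}
\begin{aligned}
\p_tf+b'\p_z\phi&=S_f:=-t^{-1}\p_Y(gf)-P_{\neq}\{\phi,W\},\\
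\p_tg+g/t&=S_g:=-(tb)^{-1}g\,\p_Y(bg)-(bJ)^{-1}\,\overline{f\p_z\phi},\\
\p_tq+g/t&=S_q:=-t^{-1}g\,\p_Yq,\\
-\Delta_t\phi-f&=R:=J_+\p_z^2\phi+D(J_-D\phi).
\end{aligned}
\end{equation}
The data at $t=1$ are $q=0$, $g=\overline{u^1_{\rm in}}/b$ and
$f=-(P_{\neq}\omega_{\rm in})(z+U,Y)$, where $\omega_{\rm in}$ is the curl of $u_{\rm in}$.
The last equation of \eqref{sys} implies
\begin{equation}\label{Rey}
\overline{f\p_z\phi}=-\p_Y\big(J^{-1}\,\overline{\p_z\phi\,D\phi}\big).
\end{equation}
We shall solve \eqref{sys} globally and then return to \eqref{Euler}.

\section{Weighted norms and main estimates}\label{secnorm}

The parameters are chosen in the following order: $N_0$, $N$, $\sigma$ large, then $\beta$
small, then $\delta\le\beta$ small. They depend only on $r_0,M,n_0$. We put $N_1=N+3$ and
$\mu=r_0/4$. Constants in $\lesssim$ depend only on $r_0,M,N$. Constants in $\lU$, and those
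denoted by $C_U$, may also depend on $U,\sigma,\beta,\delta$. None depends on $t$ or on the
solution.

\subsection{A reference shear rate}
Let $\chi_j(Y)=\chi(Y-j)$, $j\in\ZZ$, be a smooth partition of unity with
$\operatorname{supp}\chi\subset(-1,1)$, and let $\tilde\chi_j=\chi_{j-1}+\chi_j+\chi_{j+1}$.
Choose $Y_0$ such that $|b'/b|\le2\delta$ for $|\operatorname{Re}Y|\ge Y_0$, and then
$\beta_1>0$ such that $b\ge2\beta_1$ on $[-Y_0-5,Y_0+5]$. If $|b'/b|\le\delta$ on the whole
strip, take instead $\beta_1=2$. Fix a smooth nondecreasing $\Upsilon$ with $\Upsilon(s)\le s$,
$\Upsilon(s)=s$ for $s\le1/2$, and $\Upsilon(s)=1$ for $s\ge2$. Define
\[
a=a_*\Upsilon(b/\beta_1),\qquad a_*=\beta\beta_1,\qquad
\cC=\{j:\ b\ge2\beta_1\text{ on }[j-1,j+1]\}.
\]
Write $a_j=a(j)$ and $b_j=b(j)$. Since $U$ is bounded, $\sum b_j<\infty$ and $\cC$ is finite.
It is empty when $\beta_1=2$. By construction and Cauchy's estimates,
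\begin{equation}\label{aprop}
b\lU a\le\beta b,\qquad|\p_Y^i(a'/a)|\lesssim_i\delta,\qquad
a=a_*\text{ on }\operatorname{supp}\chi_j\ \ (j\in\cC),\qquad
b_j\lesssim a_j/\beta\ \ (j\notin\cC).
\end{equation}
We set $\alpha_j=b_j$ for $j\in\cC$ and $\alpha_j=\delta b_j$ otherwise. Then
$|b'|\lesssim\alpha_j$ on the part of the strip where $|\operatorname{Re}Y-j|\le3$.

\subsection{Norms and weights}
Let $v=U(Y)$, so that $\p_Y=b\p_v$ and $D=b(\p_v-t\p_z)$. We record analyticity through the
Taylor series of $F(z,v+\theta h)$:
\[
h=\frac\sigma t\log(1+ta),\qquad
\cT F=\sum_{n\ge0}\theta^n\cT_nF,\qquad\cT_nF=\frac{h^n}{n!}\p_v^nF .
\]
The Fourier transform in $(z,v)$ is normalized by
$F=\sum_k\int\widehat F(k,\zeta)e^{ikz+i\zeta v}d\zeta$. For a weight $w=(w_j(t,k,\zeta))$ and
a series $\Psi=\sum\theta^n\Psi_n$, set
\[
\cN_w(\Psi)=\sum_{j,n,k}\int w_j\,e^{\mu|k|/t}\,|\widehat{\chi_j\Psi_n}(k,\zeta)|\,d\zeta,
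\qquad\|F\|_w=\cN_w(\cT F).
\]
In formulas for weights we omit the index $j$. Thus $a$ means $a_j$, and we write
\[
\tau=at,\qquad\eta=a\zeta,\qquad X=(k,\eta),\qquad\br X=1+|k|+|\eta| .
\]
The basic weights are
\begin{gather*}
\Lambda=\frac{\br X}a,\qquad d=1+|k|+|\eta-k\tau|,\qquad d_0=\min(d,t),\qquad
\ell=1+\operatorname{dist}(\eta,\tau\ZZ),\\
\rho=\frac{a\br\eta}{(1+\tau)\ell},\qquad
\kappa=\frac{a\br\eta\log(2+\tau)}{(1+\tau)^2},\qquad
r=\frac1t+\rho+\kappa+\frac{\mu|k|}{t^2}.
\end{gather*}
Here $d$ measures the frequency in the original variables, $\rho$ is the rate of the Orr
resonances, and $\kappa$ is the rate gained from the decrease of $h$. To trade $\rho$ for
$\kappa$, let $\Pi(\tau,\cdot)$ be the continuous $1$-periodic function such that
\[
\Pi(\tau,s)=\operatorname{sgn}(s)\log(1+\tau|s|)-2s\log(1+\tau/2),\qquad|s|\le1/2,
\]
and set
\[
m=\exp\big(3\Pi(\tau,|\zeta|/t)\big),\qquad A=\Lambda^Nm,\qquad|F|_l=\|F\|_{\Lambda^l}.
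\]
A weight is called \emph{admissible} if, for some $K=K(N)$,
\begin{equation}\label{adm}
w_i(k,\zeta+\zeta')\lesssim e^{|i-j|/4}\br{a_j\zeta'}^Kw_j(k,\zeta).
\end{equation}

\begin{lem}\label{lemw}
Products of powers of $a,\br\eta,\Lambda,d,d_0,d+t,\rho,\kappa,r,m$, with exponents bounded in
terms of $N$, are admissible. Moreover
\begin{equation}\label{key}
\frac{a|k|}d\le\frac1t+\rho,\qquad\frac{a\br X}{t^2}+\frac{a\br X}{td}\lesssim r,
\end{equation}
\begin{equation}\label{mprop}
t^{-3}\lesssim m\lesssim t^3,\qquad m(\eta+\eta')\le\br{\eta'}^6m(\eta),\qquad
m=1\text{ on }\tau\ZZ .
\end{equation}
For $w=A$ and $w=A/d$, we have $\p_t\log w\le-\rho+C_*(1/t+\kappa)$ with an absolute
constant $C_*$.
\end{lem}

A function is called \emph{regular} if it is a real trigonometric polynomial in $z$ whose
coefficients are $C^1$ in $t$, with values in the Banach space of holomorphic functions on
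$\{|\operatorname{Im}Y|<r_1\}$ bounded by a multiple of $b(\operatorname{Re}Y)^{N+2}$, for some
$r_1\in(r_0/2,r_0)$. All the norms used below are finite on regular functions.

\begin{lem}\label{lemcalc}
For regular functions and admissible weights, the following hold.
\begin{enumerate}
\item[(i)] If $w(X+X')\le w^1(X)w^2(X')+w^3(X)w^4(X')$, then
\[
\|F_1F_2\|_w\lesssim\|F_1\|_{w^1}\|F_2\|_{w^2}+\|F_1\|_{w^3}\|F_2\|_{w^4}.
\]
The hypothesis is needed only for modes $k$ of $F_1$ and $k'$ of $F_2$. If the product is
projected on some modes, it is needed only when $k+k'$ is one of them.
\item[(ii)] $\|\p_YF\|_w\lU\|F\|_{\br\eta w}$, \ $\|DF\|_w\lU\|F\|_{dw}$, \
$\|b^{\pm1}F\|_w\lU\|F\|_{a^{\pm1}w}$, \ $\|b'F\|_w\lesssim\|F\|_{\alpha w}$.
\item[(iii)] If $\overline F=0$, then $\|F\|_{d^2w}\lesssim\|\Delta_tF\|_w$.
\item[(iv)] $\frac d{dt}|F|_l\le|\p_tF|_l$ for $0\le l\le N$. For $w=A$ and $w=A/d$,
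\[
\frac d{dt}\|F\|_w+\|F\|_{rw}\le\|\p_tF\|_w+\frac{C_0}t\|F\|_w ,
\]
where $C_0$ is an absolute constant.
\end{enumerate}
\end{lem}

Both lemmas are proved in Section \ref{sectech}. It is essential that $C_0$ does not depend
on $N$.

\subsection{The formal solution and its estimates}
Multiply the $k$-th Fourier mode of the data by $\lambda^{|k|+1}$, and look for a solution of
\eqref{sys} as a formal series $\sum_{p\ge1}\lambda^p(f,g,q,\phi)^{(p)}$. Each coefficient
solves the linear part of \eqref{sys}, with sources given by the previous ones. On the mode
$k\ne0$ we have
\begin{equation}\label{green}
(-\Delta_t)^{-1}=e^{iktU}G_ke^{-iktU},
\end{equation}
and $G_k$ is the convolution with $e^{-|k||Y|}/(2|k|)$. Now $U$ is bounded on the strip, and
$b(Y')\lU e^{C\delta|Y-Y'|}b(Y)$ by \eqref{aprop}. For small $\delta$, the operator
\eqref{green} is therefore bounded, and smooth in $t$, on the Banach spaces defining
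regularity. So we only have to solve linear ordinary differential equations in these spaces.
Derivatives in the sources cost an arbitrarily small part of the strip, and $1/b$ multiplies
only products. By induction, all the coefficients exist for $t\ge1$ and are regular.

Fix an order $p_0$, a time $T$ and a value $\lambda\in[0,1]$. Until Section \ref{secend} we
compute with series truncated at the order $p_0$. The norm, or the absolute value, of such a
series means $\sum_{p\le p_0}\lambda^p\|F^{(p)}\|$. Lemma \ref{lemcalc} remains true with this
convention, and all norms are finite. No constant will depend on $p_0,T,\lambda$. For
$\nu\in\{1,r\}$ put
\[
E_\nu(t)=\|f\|_{\nu A/d}+\|g\|_{\nu A}+\|q\|_{\nu A}.
\]
With $C_1=C_0+2$, define
\[
\cB_{\rm lo}=\sup_{[1,T]}\big(|f|_{N_0}+|q|_{N_0}+t|g|_{N_0}\big),\qquad
\cB_{\rm hi}=\sup_{[1,T]}t^{-C_1}E_1,\qquad\cB=\cB_{\rm lo}+\cB_{\rm hi}.
\]
In the next two statements we assume $\cB\le\eps_1$, where $\eps_1$ is small depending on $U$
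and the parameters, and $t\le T$.

\begin{prop}\label{propnl}
For $2\le l\le N-3$ and $\nu\in\{1,r\}$,
\begin{gather}
t^2|\phi|_{l-2}\lU|f|_l+|q|_{l+2},\label{lowphi}\\
\|\phi\|_{\nu Ad_0}\lesssim E_\nu,\qquad\|R\|_{\nu Ad_0/d^2}\lU\cB E_\nu,\label{highphi}\\
\|S_f\|_{A/d}+\|S_g\|_A+\|S_q\|_A\lU\cB E_r.\label{highS}
\end{gather}
\end{prop}

\begin{prop}\label{proplin}
There exist $T_1>0$ and $T_0\ge T_1+1$, depending only on $U$ and the parameters, such that for
$t\ge T_0$
\[
\|b'\p_z\phi\|_{A/d}\le\tfrac18E_r(t)+\tfrac18E_r(t-T_1)+C_U\cB\int_{t-T_1}^tE_r(s)\,ds .
\]
\end{prop}

\section{Proof of the nonlinear estimates}\label{secnl}

In this section we prove Proposition \ref{propnl}.

\subsection{Low norms}
Lemma \ref{lemcalc} gives $|F_1F_2|_l\lesssim|F_1|_l|F_2|_0+|F_1|_0|F_2|_l$. By the Neumann
series, $|J_\pm|_l\lU|q|_{l+1}$. Expanding $R$ and using part (iii), we get
\[
\|\phi\|_{d^2\Lambda^l}\lU|f|_l+|q|_2\|\phi\|_{d^2\Lambda^l}+|q|_{l+2}\|\phi\|_{d^2}.
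\]
The case $l=0$ gives $\|\phi\|_{d^2}\lU|f|_0\le1$, and then
$\|\phi\|_{d^2\Lambda^l}\lU|f|_l+|q|_{l+2}$. For $k\ne0$ we have $\tau\le d+|\eta|$, hence
$t\le d\Lambda$. This proves \eqref{lowphi}. Since
\begin{equation}\label{W}
W=(\p_Y(bg)+f)(1+J_-)+bJ_-,
\end{equation}
we also obtain, for $l\le N_0-5$,
\begin{equation}\label{low}
|f|_l+|q|_l+|J_\pm|_l+|W|_l+t|g|_l+t|D\phi|_l+t^2|\phi|_l\lU\cB .
\end{equation}

\subsection{Rules for products}
By \eqref{mprop},
\[
A(X+X')\lesssim A(X)\br{X'}^6+A(X')\br X^6 .
\]
Each product thus yields two terms in Lemma \ref{lemcalc}(i). In each term we call \emph{high}
the factor carrying $A$, and we denote its frequency by $X=(k,\eta)$. The other factor is
\emph{low}, with frequency $X'=(k',\eta')$. Weights without an argument are evaluated at $X$,
and a superscript $o$ denotes evaluation at $X^o=X+X'$.

We write $P\preceq Q$ if $P\lU\Lambda(X')^lQ$ for an absolute exponent $l$. This allows fixed
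powers of $\br{X'}$ and of $1/a$. Only finitely many such exponents occur, and they do not
depend on $N$. Hence all low factors are measured in $|\cdot|_{l_0}$ for an absolute integer
$l_0$. We take $N_0=n_0+l_0+10$, so that \eqref{low} applies to them.

From the definitions,
\begin{equation}\label{shift}
|d^o-d|\le2t\br{X'},\qquad r^o\preceq r,\qquad(d^o+t)^{-1}\preceq(d+t)^{-1}.
\end{equation}
If $k'=0$, then $(d^o)^{\pm1}\preceq d^{\pm1}$ and $d_0^o\preceq d_0$. If $k'\ne0$, then
$\tau\le d+d^o+|\eta'|$, and so
\begin{equation}\label{sep}
\frac1{d\,d^o}\preceq\frac1{td}+\frac1{td^o}.
\end{equation}
Finally, \eqref{key} at $X$ and at $X^o$ gives
\begin{equation}\label{key2}
\frac{|k|}d+\frac{\br X}{t^2}+\frac{\br X}{td}+\frac{\br X}{td^o}\preceq r,
\qquad\text{and}\qquad\frac{|k|}{d^o}\preceq r\quad\text{if }k+k'\ne0 .
\end{equation}
On the zero mode $d=\br\eta$. The Neumann series, \eqref{W} and \eqref{shift} therefore yield
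\begin{equation}\label{JW}
\|J_\pm\|_{\nu A/d}\lU\|q\|_{\nu A},\qquad\|W\|_{rA/(d+t)}\lU E_r .
\end{equation}

\subsection{The stream function}
We have
\[
\|R\|_{\nu Ad_0/d^2}\lU\|J_+\p_z^2\phi\|_{\nu Ad_0/d^2}+\|J_-D\phi\|_{\nu Ad_0/d}.
\]
When $J_\pm$ is low, $k'=0$ and the contribution is $\lU\cB\|\phi\|_{\nu Ad_0}$. When $J_\pm$
is high, \eqref{shift} gives $d_0^o/d^o\le3t\br{X'}/d$. The factor $t$ is compensated by the
decay of $D\phi$ and $\p_z^2\phi$ in \eqref{low}. By \eqref{JW}, the contribution is
$\lU\cB\|q\|_{\nu A}$. Thus
\[
\|R\|_{\nu Ad_0/d^2}\lU\cB\big(\|\phi\|_{\nu Ad_0}+E_\nu\big).
\]
On the other hand, Lemma \ref{lemcalc}(iii) gives
$\|\phi\|_{\nu Ad_0}\lesssim\|f\|_{\nu A/d}+\|R\|_{\nu Ad_0/d^2}$. For small $\eps_1$ we obtain
\eqref{highphi}, with a first constant independent of $U$.

\subsection{The vorticity equation}
Consider $t^{-1}\p_Y(gf)$ in the weight $A/d$. If $f$ is high, then $k'=0$, the factor $g/t$
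has size $\cB t^{-2}$, and $\br{\eta^o}/(t^2d^o)\preceq r/d$. If $g$ is high, we use
$\br{\eta^o}/(td^o)\preceq r$. Both contributions are $\lU\cB E_r$.

Next consider $P_{\ne}\{\phi,W\}$. If $W$ is high, the low factor has size $\cB t^{-2}$. By
\eqref{shift} and \eqref{key2},
\[
\frac{\br X}{t^2d^o}\,(d+t)\preceq\frac{\br X}{t^2}+\frac{\br X}{td^o}\preceq r .
\]
This contributes $\cB\|W\|_{rA/(d+t)}$. Suppose now that $\phi$ is high. For
$\p_z\phi\,\p_YW$ we use $|k|/d^o\preceq r\le rd_0$. For $\p_Y\phi\,\p_zW$ we have $k'\ne0$,
and \eqref{sep}, \eqref{key2} give
\[
\frac{\br\eta}{d_0\,d^o}\le\frac{\br\eta}{td^o}+\frac{\br\eta}{d\,d^o}\preceq r .
\]
These two terms contribute $\cB\|\phi\|_{rAd_0}$. In view of \eqref{JW} and \eqref{highphi},
$\|S_f\|_{A/d}\lU\cB E_r$.

\subsection{The averaged equations}
The source $S_q$ and the first part of $S_g$ have the form $t^{-1}g\,\p_YF$, up to factors
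$b^{\pm1}$. If $g$ is high we use $1/t\le r$. If $F$ is high, $g/t$ has size $\cB t^{-2}$, and
we use $\br\eta/t^2\preceq r$. The factor $1/b$ is carried by the low function.

In $b^{-1}\overline{f\p_z\phi}$ we have $k=-k'$. If $f$ is high, then
$d\le\br\eta+2t|k'|$, so $t^{-2}\preceq r/d$. If $\phi$ is high, then
$|k|/d_0\le|k|/d+|k'|/t\preceq r$. Hence $\|b^{-1}\overline{f\p_z\phi}\|_A\lU\cB E_r$.

It remains to multiply by $1+J_-$. This is harmless when $J_-$ is low. When $J_-$ is high, the
other factor has size $\cB^2t^{-2}$. Since $t^{-2}\preceq r/\br\eta$, \eqref{JW} applies. This
proves \eqref{highS} and Proposition \ref{propnl}. \qed

\section{The nonlocal term}\label{secnonloc}

The term $b'\p_z\phi$ is not small in the core of the layer. We shall reduce it to finitely many
pairings with test functions, and estimate these through the adjoint of \eqref{lin}. Sections
\ref{secadj} and \ref{secpair}, and hence {\bf(A3)}, are needed only when $\cC\neq\emptyset$.

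\subsection{A propagation estimate}\label{secadj}
Fix $k\ge1$. Let $\cA_k$ be the Banach space of holomorphic functions on
$\{|\operatorname{Im}Y|<r_0/2\}$ which are $O(e^{-k|\operatorname{Re}Y|/2})$. The operator
$G_k$ and the multiplications by $U$ and $b'$ are bounded on $\cA_k$. Put
$\Omega=\exp(k\sqrt{1+Y^2}/4)$ and
\[
\Theta_j^\sharp(\xi)=\int\chi_j\Omega\,\Theta\,e^{i\xi U}dY,\qquad
\|\Theta\|_*=\sup_{j,\xi}\frac{|\Theta^\sharp_j(\xi)|}{\varpi(b_j\xi)},\qquad
\varpi(s)=\begin{cases}\br s^{1/2},&s\ge0,\\ \br s^{-5},&s<0.\end{cases}
\]
The function $\varpi$ is increasing, and $\varpi(s+s')\le\br{s'}^6\varpi(s)$. For
$\Theta\in\cA_k$, integration by parts gives, for all $K$,
\begin{equation}\label{rapid}
|\Theta_j^\sharp(\xi)|\le C_{K,\Theta}\,e^{-|j|/4}\br{b_j\xi}^{-K}.
\end{equation}

\begin{lem}\label{lemadj}
If $\Theta(0)\in\cA_k$ and $\p_s\Theta=-ikU\Theta-ikG_k(b'\Theta)$, then $\|\Theta(s)\|_*\to0$
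as $s\to+\infty$.
\end{lem}

\begin{proof}
The solution is global in $\cA_k$. The equation is the transpose of \eqref{lin}, so
{\bf(A3)} gives $\int\Theta(s)\Phi\,dY\to0$ for all $\Phi\in C_c^\infty$.

Let $\Gamma=G_k(b'\Theta)$. By the symmetry of $G_k$,
\[
\Gamma_j^\sharp(\xi)=\sum_i\alpha_i\int H_{ij}(\xi',\xi)\,\Theta_i^\sharp(\xi')\,d\xi',
\]
where $H_{ij}$ is the kernel of Lemma \ref{lemgreen} for $\Omega^{-1}G_k\Omega$, with the
cutoffs $\tilde\chi_ib'/\alpha_i$ and $\chi_j$. By \eqref{aprop}, we have
$\alpha_i\lesssim\delta e^{|i-j|/4}b_j$ if $i\notin\cC$, and $\alpha_i\lU e^{|i-j|/4}b_j$ if
$i\in\cC$. Lemma \ref{lemgreen} then gives
\begin{gather*}
|\Gamma_j^\sharp(\xi)|\le b_j\varpi(b_j\xi)\br{b_j\xi}^{-7/4}
\big(C\delta\|\Theta\|_*+C_UQ(\Theta)\big),\\
Q(\Theta)=\max_{i\in\cC}\sup_\xi\frac{|\Theta_i^\sharp(\xi)|}{\varpi(b_i\xi)\br{b_i\xi}^{1/4}},
\end{gather*}
with $C$ independent of $U$ and $k$.

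For fixed $i$ and bounded $\xi$, the derivative $\p_\xi\Theta_i^\sharp$ is bounded by a multiple
of $\|\Theta\|_*$, as one sees by writing $U\tilde\chi_i$ as a Fourier integral in $v$. We
discard the large values of $\xi$ in $Q$ and discretize the others. For every $\epsilon>0$ this
gives finitely many $\Phi_l\in C_c^\infty$ such that
\[
Q(\Theta)\le\epsilon\|\Theta\|_*+\sum_l\Big|\int\Theta\,\Phi_l\,dY\Big| .
\]
Now use Duhamel's formula,
\[
\Theta_j^\sharp(s,\xi)=\Theta_j^\sharp(s_0,\xi-k(s-s_0))
-ik\int_{s_0}^s\Gamma_j^\sharp(s',\xi-k(s-s'))\,ds',
\]
together with $\int_{-\infty}^x\varpi(x')\br{x'}^{-7/4}dx'\lesssim\varpi(x)$. For small
$\delta$ and $\epsilon$, we get
\[
\|\Theta(s)\|_*\le\|e^{-ik(s-s_0)U}\Theta(s_0)\|_*+\frac12\sup_{[s_0,s]}\|\Theta\|_*
+C_U\sup_{s'\ge s_0}\sum_l\Big|\int\Theta(s')\Phi_l\,dY\Big| .
\]
The first term on the right is at most $\|\Theta(s_0)\|_*$, because $\varpi$ increases. It tends
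to zero as $s\to\infty$, by \eqref{rapid} and $\varpi(+\infty)=\infty$. Taking $s_0=0$ shows
that $\|\Theta(s)\|_*$ is bounded. Letting $s\to\infty$ and then $s_0\to\infty$ shows that its
upper limit is at most half of itself, hence zero.
\end{proof}

\subsection{Pairings}\label{secpair}
In this subsection constants may depend on $U$ and $k$. Let $F_k$ be the $k$-th mode of a
regular function, and let $\Psi(Y,\theta)$ be holomorphic in $|\theta|<2$. We denote by
$\cJ(F,\Psi,t)$ the sum of the absolute values of the Taylor coefficients in $\theta$ of
\[
t^N\int(\cT F_k)\,e^{-iktU}\,\Psi\,dY .
\]
For $\Theta\in\cA_k$, and $K_1=K_1(N)$ large, we also set
\begin{gather*}
I(F,\Theta,t)=t^N(1+ta_*)^{\sigma k}\Big|\int F_k(t)\,e^{-iktU}\,\Theta\,dY\Big|,\\
[\Psi]=\sup_{|\theta|<2,\ i\le K_1,\ Y\in\RR}e^{|Y|/4}|\p_Y^i\Psi| .
\end{gather*}

\begin{lem}\label{lempair}
\begin{enumerate}
\item[(i)] $\cJ(F,\Psi,t)\le C[\Psi]\,\|F\|_w$ for $w=A/d$, $rA/d$, $rAd_0$ and $rAd_0/d^2$.
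\item[(ii)] For $\Theta\in\cA_k$ there are series $\Theta^t$ such that
$I(F,\Theta,t)=\cJ(F,\Theta^t,t)$ for all $F$, and $[\Theta^t]\le C\|\Theta\|_{\cA_k}$. As
$t\to\infty$, $[\Theta^t-\Theta^\infty]\to0$, where
$\Theta^\infty=\Theta\,(a/a_*)^{-ik\sigma\theta}$.
\item[(iii)] $I(F,\Theta,t)\le(C\|\Theta\|_*+o(1))\|F\|_{rA/d}$ as $t\to\infty$. Here $C$ is
independent of $\Theta$, and the $o(1)$ is independent of $F$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Inserting $1=\sum\chi_j\tilde\chi_j$ and using Fourier inversion, we find
\begin{equation}\label{dual}
\cJ(F,\Psi,t)\le\|F\|_w\sum_n\sup_{j,\xi}
\frac{t^N\,|\int\tilde\chi_j\Psi_ne^{i\xi U}dY|}{w_j(k,kt+\xi)} .
\end{equation}
At $\zeta=kt$ we have $\Lambda\ge t$, $m=1$, $d=1+k$ and $\rho\ge a$. By admissibility, the four
weights are bounded below by $C^{-1}t^Na_j\br{b_j\xi}^{-K}$. Since $a_j^{-1}\le Ce^{|j|/4}$,
integration by parts in $Y$ and Cauchy's estimates in $\theta$ give (i).

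(ii) Write $h'=\p_vh$. The identities \eqref{chain} below imply
$\p_\theta((1+\theta h')\cT P)=\p_v(h\cT P)$. Hence $\int(1+\theta h')\cT P\,dv=\int P\,dv$ for
the decaying function $P=F_ke^{-iktv}\Theta/b$. With $h_*=\sigma t^{-1}\log(1+ta_*)$, this reads
\begin{gather*}
\int(\cT F_k)e^{-iktU}\Theta^t\,dY=e^{ikt\theta h_*}\int F_ke^{-iktU}\Theta\,dY,\\
\Theta^t:=b\,\cT(\Theta/b)\,(1+\theta h')\,e^{-ikt\theta(h-h_*)} .
\end{gather*}
The Taylor coefficients of $e^{ikt\theta h_*}$ have absolute sum $(1+ta_*)^{\sigma k}$, which
proves the identity. Next,
\[
0\le t(h_*-h)\le\sigma\log(a_*/a)\lesssim\sigma\delta|Y| .
\]
For small $\delta$, each $Y$-derivative of $\Theta^t$ is thus bounded by
$Ce^{-|Y|/3}\|\Theta\|_{\cA_k}$, uniformly in $t$ and $|\theta|<2$. Finally $h\to0$ and
$t(h-h_*)\to\sigma\log(a/a_*)$ in $C^\infty_{\rm loc}$. This proves (ii).

(iii) By (i) and (ii), we may use \eqref{dual} with $\Psi=\Theta^\infty$ and $w=rA/d$. By the
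bounds just proved, large values of $n$, $|j|$ or $|\xi|$ contribute arbitrarily little,
uniformly in $t$. For bounded $j,\xi$ and $\zeta=kt+\xi$, we have as $t\to\infty$
\[
\Lambda/t\to k,\qquad\rho\to ak\br{a\xi}^{-1},\qquad
m\to\br{a\xi}^{3\operatorname{sgn}\xi},\qquad d=k+\br{a\xi}.
\]
Therefore $\liminf t^{-N}w_j\ge C^{-1}a_j\varpi(b_j\xi)$, with $C$ independent of $j,\xi$.
On the other hand, $\Theta^\infty$ is the product of $\Omega\Theta$ and
$\Omega^{-1}(a/a_*)^{-ik\sigma\theta}$. Near $Y=j$, each derivative of the second factor is
bounded by $Ca_j$ for $|\theta|<2$. Cutting off this factor and writing it as a Fourier integral
in $v$, we get
\[
\Big|\int\tilde\chi_j\Theta^\infty_ne^{i\xi U}dY\Big|\le C2^{-n}a_j\varpi(b_j\xi)\|\Theta\|_* .
\]
This proves (iii).
\end{proof}

\subsection{Proof of Proposition \ref{proplin}}
\emph{Step 1: reduction to a compact set.} By Lemma \ref{lemcalc}(ii) and \eqref{key},
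\[
\|b'\p_z\phi\|_{A/d}\lesssim\|\phi\|_{(\alpha/a)rA}.
\]
We compare the right side with $\|\phi\|_{rAd_0}\lesssim E_r$. The indices $j\notin\cC$
contribute at most $C(\delta/\beta)E_r$, with $C$ independent of $U$. We take $\delta$ so small
that this is at most $E_r/32$. If $\cC=\emptyset$, the proof is complete.

For $j\in\cC$, the region $d\ge K_0$ contributes at most $C_UE_r/K_0$ when $t\ge K_0$. We fix
$K_0$ so that this is at most $E_r/32$. In the remaining region $rA\le C_Ut^N$. Since $\phi$ is
real, we obtain $\|b'\p_z\phi\|_{A/d}\le E_r/16+C_U\cK$, where
\[
\cK=\sup\big\{\cJ(\phi,\,b\chi_je^{-i\xi U},\,t):\
1\le k\le K_0,\ j\in\cC,\ |\xi|\le K_0/a_*\big\}.
\]

\emph{Step 2: finitely many test functions.} Fix $k\le K_0$ and $\epsilon>0$. The functions
$\Phi=b\chi_je^{-i\xi U}$ in $\cK$ form a compact set for $[\,\cdot\,]$. Since $a=a_*$ on their
supports,
\[
\Theta^\infty-\Phi=(\Theta-\Phi)(a/a_*)^{-ik\sigma\theta}.
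\]
This is arbitrarily small in $[\,\cdot\,]$ if $\Theta\in\cA_k$ is a suitable Gaussian
mollification of $\Phi$. By Lemma \ref{lempair}(i),(ii), there are finitely many
$\Theta_l\in\cA_k$ such that, for large $t$ and all these $\Phi$,
\[
\cJ(\phi,\Phi,t)\le\epsilon E_r(t)+\max_lI(\phi,\Theta_l,t).
\]

\emph{Step 3: duality.} Fix $l$, and let $\Theta(s)$ be the solution in Lemma \ref{lemadj} with
$\Theta(0)=G_k\Theta_l$. By \eqref{green} and $-\Delta_t\phi=f+R$,
\[
I(\phi,\Theta_l,t)\le I(f,\Theta(0),t)+I(R,\Theta(0),t).
\]
The function $e^{-iktU}f_k$ solves \eqref{lin} with the source
$e^{-iktU}(S_f)_k-ikb'G_k(e^{-iktU}R_k)$. We pair it at time $t-s$ with $\Theta(s)$,
differentiate in $s$, and integrate over $[0,T_1]$. For $t$ large in terms of $T_1$, the factor
$t^N(1+ta_*)^{\sigma k}$ changes by at most a factor $2$ on $[t-T_1,t]$. Hence
\begin{multline*}
I(f,\Theta(0),t)\le2I(f,\Theta(T_1),t-T_1)\\
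+2\int_0^{T_1}\Big(I(S_f,\Theta(s),t-s)+kI\big(R,G_k(b'\Theta(s)),t-s\big)\Big)ds .
\end{multline*}
By Lemmas \ref{lemadj} and \ref{lempair}(iii), we can choose $T_1$, and then $T_0$, so that the
first term on the right is at most $\epsilon E_r(t-T_1)$ for $t\ge T_0$. One choice serves for
the finitely many pairs $(k,l)$. The terms containing $S_f$ and $R$ are estimated by Lemma
\ref{lempair}(i),(ii) and Proposition \ref{propnl}. We conclude that
\[
\cK\le\epsilon E_r(t)+\epsilon E_r(t-T_1)
+C_{U,\epsilon}\,\cB\Big(E_r(t)+\int_{t-T_1}^tE_r\Big).
\]
None of these choices depends on the solution. Taking $\epsilon$ small, and then $\eps_1$ small,
ends the proof. \qed

\section{Proof of Theorem \ref{main}}\label{secproof}

\subsection{Closing the estimates}
We choose $N$ so large that $\vartheta=8/(N-1-N_0)$ satisfies $(C_1+4)\vartheta\le1/10$.
Assume $\cB\le\eps_1$.

By \eqref{data}, the $k$-th mode of the data is bounded by
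$C\eps\br ke^{-r_0|k|}b^{N+2}$ on a smaller strip, apart from the factor $e^{ikv}$. Moreover
$\cT e^{ikv}=e^{ikv}e^{ik\theta h}$ and $h\le\sigma\beta$. Since $\mu+2\sigma\beta<r_0$ and
$\sum b_j<\infty$, the initial norms entering $\cB$ are $\lU\eps$.

\emph{The high norm.} Lemma \ref{lemcalc}(iv), \eqref{sys} and \eqref{highS} give
\[
\frac d{dt}E_1+E_r\le\frac{C_1}tE_1+\|b'\p_z\phi\|_{A/d}+C_U\cB E_r .
\]
On $[1,T_0]$ we use $\|b'\p_z\phi\|_{A/d}\lU\|\phi\|_A\lesssim E_1$. Gronwall's lemma gives
$E_1+\int_1^tE_r\lU\eps$ on this interval. For $t\ge T_0$, we multiply by $t^{-C_1}$, integrate,
and apply Proposition \ref{proplin}:
\[
t^{-C_1}E_1(t)+\int_1^ts^{-C_1}E_r\,ds\le C_U\eps
+\Big(\frac14+C_U(1+T_1)\cB\Big)\int_1^ts^{-C_1}E_r\,ds .
\]
For small $\eps_1$ it follows that $\cB_{\rm hi}\lU\eps$.

\emph{The low norm.} Since $m\gtrsim t^{-3}$ and $d\lesssim t\Lambda$, we have
$|f|_{N-1}+|q|_{N-1}+t|g|_{N-1}\lesssim t^{C_1+4}\cB_{\rm hi}$. Set
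$\cB'=\cB_{\rm lo}^{1-\vartheta}\cB_{\rm hi}^\vartheta\le\cB$. H\"older's inequality and
\eqref{lowphi} give
\[
|f|_{N_0+8}+|q|_{N_0+8}+t|g|_{N_0+8}\lU\cB't^{1/10},\qquad|\phi|_{N_0+4}\lU\cB't^{-19/10}.
\]
By \eqref{Rey},
\[
t\,\big|(bJ)^{-1}\overline{f\p_z\phi}\big|_{N_0}\lU t^2|\phi|_{N_0+3}^2(1+|q|_{N_0+3})^2
\lU\cB^2t^{-8/5}.
\]
Each of the other terms in $S_f$, $S_q$ and $tS_g$ contains $\phi$, $g/t$, or two factors $g$.
Therefore
\[
|S_f|_{N_0}+|S_q|_{N_0}+t|S_g|_{N_0}\lU\cB^2t^{-3/2},\qquad
|b'\p_z\phi|_{N_0}\lU\cB't^{-19/10}.
\]
We apply the first inequality of Lemma \ref{lemcalc}(iv) to $tg$, which satisfies
$\p_t(tg)=tS_g$, then to $q$, and then to $f$. This gives $\cB_{\rm lo}\lU\eps+\cB'+\cB^2$. By
Young's inequality, $\cB_{\rm lo}\lU\eps+\cB_{\rm hi}+\cB^2$.

We have shown that $\cB\le\eps_1$ implies $\cB\le C_U\eps$. For fixed $p_0$ and $T$, the quantity
$\cB$ is continuous in $\lambda$ and vanishes at $\lambda=0$. If $C_U\eps_0<\eps_1$, we conclude
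that $\cB\le C_U\eps$ at $\lambda=1$, for all $p_0$ and $T$.

\subsection{Return to the Euler equations}\label{secend}
Let $p_0\to\infty$. The series converge absolutely at $\lambda=1$ in the norms above, so
products may be rearranged. Their sums solve \eqref{sys} for all $t\ge1$, with the required
data. They satisfy
\begin{equation}\label{final}
|f|_{N_0}+|q|_{N_0}+t|g|_{N_0}+t^2|\phi|_{N_0-4}
+t^2|\p_tf|_{N_0-5}+t^2|\p_tq|_{N_0-5}\lU\eps ,
\end{equation}
where the last three bounds follow from \eqref{lowphi} and \eqref{sys}. The term $n=0$ of the
norm $|F|_l$ controls $b^{-l}F$ and its $(z,Y)$-derivatives up to the order $l$, in $L^\infty$.

In particular $Y\mapsto Y+q$ is a diffeomorphism, and $b(Y)\approx b(y)$. Formula \eqref{vel}
defines a divergence free field with the right initial value, which transports its own
vorticity. Thus $\p_tu+u\cdot\nabla u$ is curl free. The average of its first component is
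constant and vanishes at infinity, so it is the gradient of a periodic function. Hence $u$
solves \eqref{Euler}. By the usual energy estimate, it is the only smooth solution for which
$u-(U,0)$ is continuous in time with values in $H^3$.

The bounds on $u^2$ and $u^1-\overline{u^1}$ follow from \eqref{vel} and \eqref{final}.
Furthermore,
\[
\p_t\overline{u^1}=-\p_y\overline{u^1u^2}=\p_y\big(J^{-1}\overline{D\phi\,\p_z\phi}\big)
\]
is $O(\eps^2t^{-3}b)$, together with its first $n_0+1$ derivatives in $y$. This defines
$U_\infty$, gives the stated bounds on it, and completes the proof of \eqref{damp}.

By \eqref{coord}, $tU(Y(t,y))-tU_\infty(y)$ converges in $C^{n_0+1}$ at the rate $\eps/t$. By
\eqref{final} and \eqref{W}, so do $Y(t,y)-y$ and $W(t,z,Y)$. Composing these functions in
$-\omega=b+W$ gives \eqref{scat}. Returning to the original initial time only changes
$\omega_\infty$ by a fixed shift in $x$ depending on $y$. \qed

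\section{Technical lemmas}\label{sectech}

\subsection{Proof of Lemma \ref{lemw}}
We have $(1+\tau)|k|\le d+|\eta|$, $\ell\le d$, $a/(1+\tau)\le1/t$ and $1+\tau\le2t$. These
inequalities give \eqref{key}. Next,
\[
|\Pi|\le\log(1+\tau/2),\qquad|\tau\p_\tau\Pi|\le1,\qquad
\p_s\Pi=\frac\tau{1+\tau\operatorname{dist}(s,\ZZ)}-2\log(1+\tau/2).
\]
Over an interval of length $s'\le1$, each of the two terms of this difference has an integral
between $0$ and $2\log(1+\tau s'/2)$. By periodicity,
$|\Pi(\tau,s+s')-\Pi(\tau,s)|\le2\log(1+\tau|s'|/2)$ for all $s,s'$. This proves \eqref{mprop}.

Under $\eta\to\eta+\eta'$, each listed weight changes by at most a fixed power of $\br{\eta'}$.
Under $j\to i$ at fixed $\zeta$, it changes by at most a fixed power of
$\max(a_i/a_j,a_j/a_i)\le e^{C\delta|i-j|}$. This gives \eqref{adm} for small $\delta$.

Finally,
\[
\frac d{dt}\Pi(\tau,|\zeta|/t)\le\frac1t
-\frac{a|\eta|}{\tau^2}\Big(\frac\tau\ell-2\log(1+\tau/2)\Big)
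\le-\rho+\frac2t+C\kappa .
\]
The second inequality is immediate for $\tau\ge1$. For $\tau\le1$ the bracket is $O(\tau^2)$,
and $\rho+a|\eta|\le C\kappa$. Since $-\p_t\log d\le a|k|/d\le1/t+\rho$, the last assertion
follows. \qed

\subsection{The Green function}
We say that a function of $(Y,\theta)$, holomorphic in $|\theta|<2$, is $O(\gamma_j)$ if each of
its $Y$-derivatives is $\lesssim\gamma_j$ on $|Y-j|\le2$. The constant may depend on the order
of the derivative.

\begin{lem}\label{lemgreen}
Let $k\ne0$, and let $G$ be $G_k$ or $\Omega^{-1}G_k\Omega$, where
$\Omega=\exp(|k|\sqrt{1+Y^2}/4)$. Let $\psi,\psi'$ be $O(1)$ functions of $Y$, supported in
$|Y-i|\le2$ and $|Y-j|\le2$ respectively. Define $H_{ij}$ by
\[
\psi\,G(\psi'e^{i\xi'U})=\int H_{ij}(\xi,\xi')e^{i\xi U}d\xi .
\]
Then for every $K$, with constants depending only on $K,r_0,M$ and the bounds on $\psi,\psi'$,
\[
|H_{ij}(\xi,\xi')|\le C\begin{cases}
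b_i\br{b_i(\xi-\xi')}^{-K}(k^2+b_i^2\xi^2)^{-1},&|i-j|\le4,\\
b_i\,k^{-2}e^{-|i-j|/2}\br{b_i\xi}^{-K}\br{b_j\xi'}^{-K},&|i-j|\ge5.
\end{cases}
\]
\end{lem}

\begin{proof}
By {\bf(A1)}, $s=(U(Y)-U(i))/b_i$ is a coordinate on $|Y-i|\le7$, with uniform bounds on all
derivatives of the coordinate change and of its inverse.

If $|i-j|\ge5$, the kernel of $G$ is smooth on the supports. Its derivatives are bounded by
$C|k|^Ce^{-3|k|(|i-j|-4)/4}\le Ck^{-2}e^{-|i-j|/2}$, and we integrate by parts in both
variables.

If $|i-j|\le4$, use the variables $s$ and $s_1=s-s'$, where $s'$ is the coordinate of the
integration point. For $\pm s_1\ge0$, the localized kernel has the form
$|k|^{-1}B(s,s_1)\exp(-|k||s_1|n_\pm(s,s_1))$. Here $B$ is smooth and compactly supported, and
$n_\pm$ are smooth and bounded below, all uniformly. Any $s$-derivative of this kernel is
continuous at $s_1=0$ and has $L^1$ norm at most $Ck^{-2}$. Its second derivative in $s_1$ is a
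measure of bounded mass. The phase is $b_i(\xi-\xi')s+b_i\xi's_1$, so
\[
|H_{ij}|\le Cb_i\br{b_i(\xi-\xi')}^{-K-2}(k^2+b_i^2\xi'^2)^{-1}.
\]
This implies the first bound.
\end{proof}

\subsection{Proof of Lemma \ref{lemcalc}}
\emph{Preliminaries.} By {\bf(A1)}, $U^{-1}$ is holomorphic on the discs $|v-U(Y)|<c_1b(Y)$,
$Y\in\RR$, and maps them within distance $r_0/4$ of $Y$, where $c_1=c_1(r_0,M)>0$. Now
$h\le\sigma a\le\sigma\beta b$. If $\sigma\beta$ is small, $\cT F$ therefore converges for
$|\theta|\le2$ whenever $F$ is holomorphic on $|\operatorname{Im}Y|<r_0/2$. For regular $F$,
each mode of $\cT F$ is $O(C_Fb_j^{N+2})$, which shows that the norms are finite. With
$h'=\p_vh=\sigma a'/(b(1+ta))$, we also have
\begin{equation}\label{symb}
\frac{\cT b}b-1=O(\sigma\beta),\qquad\cT b'=O(\alpha_j),\qquad
h'=O(\sigma\delta),\qquad tbh'=O(\sigma\delta).
\end{equation}
The map $\cT$ is multiplicative, and the chain rule gives
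\begin{equation}\label{chain}
\p_v\cT F=(1+\theta h')\,\cT\p_vF,\qquad\p_\theta\cT F=h\,\cT\p_vF .
\end{equation}

Let $P=O(\gamma_j)$. The Fourier transform of $\tilde\chi_jP_n$, weighted by $\br{b_j\zeta}^K$,
has $L^1$ norm $\lesssim2^{-n}\gamma_j$. Writing $\chi_jP\Psi=(\tilde\chi_jP)(\chi_j\Psi)$, we
obtain
\begin{equation}\label{mult}
\cN_w(P\Psi)\lesssim\cN_{\gamma w}(\Psi).
\end{equation}
In the same way, $\chi_j'\Psi=\chi_j'\sum_{|i-j|\le1}\chi_i\Psi$ shows that replacing $\chi_j$
by $\chi_j'$ in $\cN_w$ costs only a constant. These arguments use \eqref{adm} only for
$|i-j|\le1$, and with $b_j$ in place of $a_j$. They thus apply also to weights containing powers
of
\[
\tilde d=1+|k|+b_j|\zeta-kt|,\qquad\text{which satisfies}\quad d\le\tilde d\lU d .
\]

\emph{Parts (i) and (ii).} For (i), write
$\chi_j\cT(F_1F_2)=(\chi_j\cT F_1)(\tilde\chi_j\cT F_2)$ and use the convolution inequality in
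$(n,k,\zeta)$. Next, \eqref{symb} and \eqref{chain} give $\cT\p_YF=O(1)\p_Y\cT F$ and
\begin{equation}\label{TD}
\cT DF=\frac{\cT b}{b(1+\theta h')}\,(D-\theta\,tbh'\p_z)\cT F=(D+D_1)\cT F,
\end{equation}
where $D_1=O(\sigma\beta)D+O(\sigma\beta)\p_z$. Together with \eqref{mult}, this proves (ii).

\emph{Part (iii).} We first claim that $\cN_{\tilde d^2w}(\Psi)\lesssim\cN_w(\Delta_t\Psi)$ for
$\Psi=\cT F$, where $\Delta_t$ acts on each coefficient. We use \eqref{green}, and Lemma
\ref{lemgreen} with the cutoffs $\chi_i,\tilde\chi_j$. It is enough to check that
\[
\sum_i\int(\tilde d^2w)_i(k,kt+\xi)\,|H_{ij}(\xi,\xi')|\,d\xi\lesssim w_j(k,kt+\xi').
\]
For $|i-j|\le4$ this follows directly from \eqref{adm}. For $|i-j|\ge5$ we compare the weights
through the frequency $kt$:
\[
w_i(k,kt+\xi)\lesssim e^{|i-j|/4}\br{b_i\xi}^K\br{b_j\xi'}^Kw_j(k,kt+\xi').
\]
The claim follows. By \eqref{TD},
$\Delta_t\cT F=\cT\Delta_tF-(DD_1+D_1D+D_1^2)\cT F$. Hence
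\[
\|F\|_{\tilde d^2w}\lesssim\|\Delta_tF\|_w+\sigma\beta\|F\|_{\tilde d^2w},
\]
and the last term is absorbed for small $\beta$.

\emph{Part (iv).} We have $\p_t\cT_nF=\cT_n\p_tF-nt^{-1}c(ta)\,\cT_nF$, where
\[
c(\tau)=1-\frac\tau{(1+\tau)\log(1+\tau)}\approx\frac\tau{1+\tau},\qquad
|(\tau\p_\tau)^ic|\lesssim_ic .
\]
With $c_j=c(ta_j)$, \eqref{aprop} gives $c(ta)-c_j=O(\delta c_j)$. Put
$Z=\cN_{c_jw/t}(\p_\theta\cT F)$. We differentiate $|\widehat{\chi_j\cT_nF}|$ in time, and bound
the error $c(ta)-c_j$ as in \eqref{mult}. For small $\delta$ this yields
\begin{equation}\label{en}
\frac d{dt}\|F\|_w+\frac12Z+\|F\|_{\mu|k|w/t^2}\le\|\p_tF\|_w+\|F\|_{\p_tw},
\end{equation}
where the weight in the last term keeps its sign. Taking $w=\Lambda^l$ proves the first
assertion.

For the second, \eqref{chain} gives
\[
a_j\p_v(\chi_j\cT F)=\frac{a_j}h(1+\theta h')\,\chi_j\p_\theta\cT F+\frac{a_j}b\,\chi_j'\cT F .
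\]
Here $a_j/h=O\big(\tau/(\sigma\log(1+\tau))\big)$ and $a_j/b=O(\beta)$. Moreover
\[
\frac\kappa{\br\eta}\le\frac1t,\qquad
\frac\kappa{\br\eta}\cdot\frac\tau{\log(1+\tau)}\lesssim\frac{c_j}t .
\]
It follows that, for small $\beta$,
\[
\|F\|_{\kappa w}\le\frac C\sigma Z+\frac2t\|F\|_w,\qquad C=C(r_0,M,N).
\]
We choose $\sigma\ge2(C_*+1)C$ and insert the last bound of Lemma \ref{lemw} in \eqref{en}. This
gives the second assertion, with $C_0=3C_*+3$. \qed

\begin{thebibliography}{99}
\bibitem{BM} J. Bedrossian and N. Masmoudi. Inviscid damping and the asymptotic stability of
planar shear flows in the 2D Euler equations. \emph{Publ. Math. IH\'ES} 122 (2015), 195--300.
\bibitem{CZZ} M. Coti Zelati and C. Zillinger. On degenerate circular and shear flows: the point
vortex and power law circular flows. \emph{Comm. Partial Differential Equations} 44 (2019).
\bibitem{DM} Y. Deng and N. Masmoudi. Long-time instability of the Couette flow in low Gevrey
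spaces. \emph{Comm. Pure Appl. Math.} 76 (2023).
\bibitem{GNR} E. Grenier, T. T. Nguyen and I. Rodnianski. Landau damping for analytic and Gevrey
data. \emph{Math. Res. Lett.} 28 (2021).
\bibitem{GNRS} E. Grenier, T. T. Nguyen, F. Rousset and A. Soffer. Linear inviscid damping and
enhanced viscous dissipation of shear flows by using the conjugate operator method.
\emph{J. Funct. Anal.} 278 (2020); arXiv:1804.08291.
\bibitem{GL} D. Guo and X. Luo. Asymptotic stability of shear flows for 2D Euler equations at
Yudovich regularity. arXiv:2603.20065.
\bibitem{HIZ} S. He, S. Iyer and W. Zhao. Nonlinear inviscid damping of Couette flow with
vorticity perturbations supported up to the boundary. arXiv:2610.29975.
\bibitem{IJ1} A. D. Ionescu and H. Jia. Inviscid damping near the Couette flow in a channel.
\emph{Comm. Math. Phys.} 374 (2020).
\bibitem{IJ3} A. D. Ionescu and H. Jia. Axi-symmetrization near point vortex solutions for the
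2D Euler equation. \emph{Comm. Pure Appl. Math.} 75 (2022).
\bibitem{IJ2} A. D. Ionescu and H. Jia. Non-linear inviscid damping near monotonic shear flows.
\emph{Acta Math.} 230 (2023).
\bibitem{Lin} Z. Lin. Instability of some ideal plane flows. \emph{SIAM J. Math. Anal.} 35
(2003).
\bibitem{LZ} Z. Lin and C. Zeng. Inviscid dynamical structures near Couette flow.
\emph{Arch. Ration. Mech. Anal.} 200 (2011).
\bibitem{MZ} N. Masmoudi and W. Zhao. Nonlinear inviscid damping for a class of monotone shear
flows in a finite channel. \emph{Ann. of Math.} 199 (2024).
\bibitem{WZZ} D. Wei, Z. Zhang and W. Zhao. Linear inviscid damping for a class of monotone
shear flow in Sobolev spaces. \emph{Comm. Pure Appl. Math.} 71 (2018).
\end{thebibliography}
\end{document}
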